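\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the extinction of convex droplets for the stochastic Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sharp interface limit of the Allen-Cahn equation with a spatially constant noise is the flow $V=-H+\sigma\dot W$. We prove a stochastic version of the theorems of Gage-Hamilton and Huisken for this flow. In every dimension and for every $\sigma$, a strictly convex surface stays smooth until it shrinks to a point. The shape of this point has a phase transition at $\sigma=2$, independently of the dimension. For $\sigma<2$ the eccentricity tends to $1$ or to $\infty$, and for generic initial surfaces both cases have positive probability. For $\sigma\geq2$ and generic initial surfaces the point is almost surely not round. The equation studied by Weber \cite{We} has $\sigma=3/\sqrt2$ and belongs to the second regime.
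\end{abstract}

\section{Introduction and main result}

{\em 1. Setting and main result:} Let $n\geq2$ and $a_0>0$. Let $W$ be a Brownian motion and $\xi^\varepsilon$ the derivative of its mollification at scale $\varepsilon^\gamma$. Consider
\begin{equation}\label{SAC}
\partial_tu^\varepsilon=\Delta u^\varepsilon+\varepsilon^{-2}\bigl(u^\varepsilon-(u^\varepsilon)^3\bigr)-\varepsilon^{-1}a_0\,\xi^\varepsilon(t),\qquad x\in\R^n .
\end{equation}
By \cite{Fu,We,LS}, in the limit $\varepsilon\downarrow0$ the boundary $\Sigma_t$ of a droplet $K_t$ of the phase $-1$ moves with outward normal velocity
\begin{equation}\label{SMCF}
V=-H+\sigma\dot W(t),\qquad \sigma=\tfrac{3}{\sqrt2}\,a_0 ,
\end{equation}
where $H$ is the sum of the principal curvatures. The classical solutions of \cite{Fu,DLN,We} exist until the curvature degenerates. We determine when and how this happens for convex droplets.

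Throughout, $\Sigma_0=\partial K_0$ is compact, smooth and strictly convex, meaning that its principal curvatures are positive. Let $T$ be the maximal time up to which (\ref{SMCF}) has a solution with these properties. Write $r(K)$ for the inradius of $K$ and
\[
E(t)=\frac{\text{circumradius of }K_t}{r(K_t)}
\]
for the eccentricity. A {\em disc} is an $(n-1)$-dimensional ball. The extinction is called {\em round} if $E(t)\to1$ as $t\uparrow T$. It is called {\em flat} if $K_t$ contains a disc whose radius, divided by $r(K_t)$, tends to infinity. Flat extinction implies $E(t)\to\infty$, and in the plane the two are equivalent. With $h_0$ the support function of $K_0$, put
\[
Q=\int_{S^{n-1}}h_0(p)\Bigl(p\otimes p-\frac1n I\Bigr)\,\mathrm dp .
\]

\begin{thm}\label{MR}
Let $n\geq2$ and $\sigma>0$.
\begin{itemize}
\item[(i)] Almost surely $T<\infty$ and $K_t$ shrinks to a single point as $t\uparrow T$.
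\item[(ii)] Let $\sigma<2$. Then almost surely $E(t)\to1$ or $E(t)\to\infty$. The probability of round extinction is positive, and it tends to $1$ as $\sigma\to0$.
\item[(iii)] Let $\sigma\geq2$ and $Q\neq0$. Then almost surely the extinction is not round. If moreover $\sigma^2<2n+10$, then almost surely $\limsup_{t\uparrow T}E(t)=\infty$, and for $n=2$ the extinction is almost surely flat.
\item[(iv)] If the smallest eigenvalue of $Q$ is simple, then flat extinction has positive probability for every $\sigma>0$.
\end{itemize}
\end{thm}

Some condition is needed in (iii) and (iv), because spheres remain spheres. Both conditions on $Q$ are open and dense, and they hold for every ellipsoid with a unique shortest axis. For $n\geq3$ we do not decide whether the $\limsup$ in (iii) is a limit, and we do not classify the shapes between round and flat.

\begin{cor}\label{cor}
Let $\gamma<\frac12$ and $u^\varepsilon(\cdot,0)=\tanh\bigl(d_0/(\sqrt2\varepsilon)\bigr)$, where $d_0$ is the signed distance to $\Sigma_0$, negative inside. Almost surely, for all $0<t<T$, $u^\varepsilon(\cdot,t)$ tends to $-1$ inside and to $+1$ outside the smooth surface $\Sigma_t$. For the amplitude $a_0=1$ of \cite{We} and $Q\neq0$, the eccentricity of the limiting droplet is almost surely unbounded.
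\end{cor}

The value $\sigma=2$ can be understood from a nearly spherical droplet of radius $R$. In the time $\mathrm d\tau=\mathrm dt/R^2$, It\^o's formula shows that $R$ decays at the exponential rate $n-1+\sigma^2/2$. An ellipsoidal perturbation of the support function does not feel the noise and decays at the rate $n+1$. The two rates agree at $\sigma=2$.
\vskip2ex

{\em 2. Two properties of the noise:} Brownian motion has exceptional times at which it moves much faster than diffusively. We need that it never does so at all small scales at once.

\begin{prop}\label{scales}
There is a constant $M$ such that almost surely, for all $t>0$ simultaneously,
$\liminf_{s\downarrow0}s^{-1/2}\osc_{[t-s,t]}W\leq M$.
\end{prop}
\begin{proof}
Extend $W$ to a two-sided Brownian motion. For fixed $t'$ let $X_k=2^k\osc_{[t'-2\cdot4^{-k},t']}W$. Then $X_k\leq\sum_{i\geq k}2^{k-i}\xi_i$, where $\xi_i$ is $2^i$ times the oscillation over $[t'-2\cdot4^{-i},t'-2\cdot4^{-i-1}]$. The $\xi_i$ are i.i.d.\ with Gaussian tails, so $\EE\exp(X_1+\dots+X_m)\leq C^m$.

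Suppose that $\osc_{[t-4^{-k},t]}W>M2^{-k}$ for some $t\leq L$ and all $k\geq k_0$. Then for every $m$ the first point $t'\geq t$ of $4^{-m}\mathbb Z$ has $X_1+\dots+X_m\geq M(m-k_0)$. This has probability at most $(L+2)(4C)^me^{-M(m-k_0)}$, which tends to zero if $M$ is large.
\end{proof}

\begin{prop}\label{zeros}
Let $\mathcal O$ be an open subset of a separable Banach space carrying a Gaussian measure with full support. Let $\Gamma\colon\mathcal O\to\R^k$ be real analytic and not identically zero on any component of $\mathcal O$. Then $\{\Gamma=0\}$ is a null set.
\end{prop}
\begin{proof}
Fix a countable subset of the Cameron-Martin space which is dense in the Banach space. At a zero $x$ some Taylor term of $\Gamma$ does not vanish. Hence $x$ is an isolated zero on $x+\R v$ for some $v$ in this subset. For fixed $v$ the set of such $x$ meets each line of direction $v$ in a countable set, so it is null.
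\end{proof}

{\em 3. Motivation and related works:} Without noise, convex surfaces shrink to round points. This is due to Gage and Hamilton \cite{GH} for $n=2$ and to Huisken \cite{Hu} for $n\geq3$. Funaki \cite{Fu} derived (\ref{SMCF}) for convex curves, up to a stopping time which controls the curvature. Weber \cite{We} treated arbitrary dimensions for short times, building on Dirr, Luckhaus and Novaga \cite{DLN}. Xu and Zhou \cite{XZ} recently obtained the short time limit for space-dependent noise. Lions and Souganidis \cite{LS} proved convergence for all times to the level set solution of (\ref{SMCF}). Their theorem does not address the regularity or the shape of the front.

The known qualitative results on the flow concern other questions. Selection among non-unique evolutions is studied in \cite{DLN,SY}, and the large time behavior of periodic graphs in \cite{DHR}. In \cite{ACM} a planar variant with an additional drift is shown to have infinite lifetime for convex sets with enough symmetry. To our knowledge neither (i) nor the transition at $\sigma=2$ was known, even for $n=2$.

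We borrow several tools. The subtraction of the noise is from \cite{DLN}, and the Gauss map parametrization was used for (\ref{SMCF}) in \cite{Fu}. The weight in Lemma \ref{double} goes back to Ecker and Huisken \cite{EH}. Gassiat and Gess \cite{GG} bounded second derivatives of solutions of stochastic Hamilton-Jacobi equations by one-dimensional processes. The barrier in Lemma \ref{cyl} is modelled on Angenent's ovals \cite{An}, and the cone inequality (\ref{cone}) is familiar from inertial manifolds \cite{MS}.
\vskip2ex

{\em 4. Structure of the paper:} Section 2 describes the flow of convex bodies, and Section 3 proves (i). Section 4 shows that flat extinction is stable for every $\sigma>0$. Section 5 treats nearly round droplets and completes the proof. Constants $c,C$ depend on $n$ and $\sigma$ unless stated otherwise.

\section{Stochastic motion by mean curvature of convex bodies}

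Put $N=n-1$ and $w=\sigma W$, and let $B$ be the closed unit ball. If $h$ is the support function of a smooth strictly convex body, the principal radii of curvature are the eigenvalues of $\rr[h]=\nabla^2h+hI$ on $S^N$. Thus (\ref{SMCF}) reads
\begin{equation}\label{supp}
\partial_t(h-w)=-\tr\bigl(\rr[h]^{-1}\bigr)=-H .
\end{equation}
This makes sense path by path. The signed distance $\max_p(x\cdot p-h(t,p))$ then solves the equation of \cite{DLN,We}. We allow any path $w$ with $w(0)=0$ that lies locally in the closure $\mathcal W$ of the smooth paths in $C^{1/4}$. Equation (\ref{supp}) has a comparison principle and is invariant under Brownian scaling.

\begin{lemma}\label{exist}
Equation (\ref{supp}) has a unique maximal solution with $\rr[h]>0$, defined on $[0,T)$ and smooth in $p$. For each $t$ the set of data $(h_0,w)$ with $T>t$ is open. On this set the solution depends continuously on the data, with all spatial derivatives, and $w\mapsto h(t)\in C^2$ is real analytic.
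\end{lemma}
\begin{proof}
The function $g=h-w$ solves $\partial_tg=-\tr(\rr[g]+wI)^{-1}$. This is a parabolic equation which is H\"older continuous in time, and local existence is classical \cite{Lu}. The map $(w,g)\mapsto\bigl(\partial_tg+\tr(\rr[g]+wI)^{-1},g(0)\bigr)$ is analytic between the parabolic H\"older spaces of exponents $5/2$ and $1/2$. Its derivative in $g$ is invertible by Schauder theory, so the analytic implicit function theorem applies. Higher derivatives are handled by differentiating in $p$.
\end{proof}

In particular, estimates that involve only the size of $w$ may be proved for smooth $w$. In the normal parametrization the position $X$, the outer normal $\nu$ and the Weingarten map $A$ satisfy
\begin{equation}\label{evol}
(\partial_t-\Delta)X=\dot w\nu,\qquad(\partial_t-\Delta)\nu=|A|^2\nu,\qquad(\partial_t-\Delta)A=|A|^2A-\dot wA^2 .
\end{equation}
Let $\rho(t)$ and $\bar\rho(t)$ be the smallest and the largest radius of curvature of $\Sigma_t$. The maximum principle for $A$ gives, for $s\leq t$,
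\begin{equation}\label{radii}
\rho(t)\geq\rho(s)+w(t)-w(s)-\int_s^t\frac N\rho,\qquad \bar\rho(t)\leq\bar\rho(0)+w(t).
\end{equation}

\begin{lemma}\label{reg}
If $\rho\geq\rho_0>0$ on $[t-s,t]$, then each derivative of $A$ at time $t$ is bounded in terms of $n,\rho_0,s$ and the H\"older norm of $w$. If $T<\infty$, then $\inf_{[0,T)}\rho=0$.
\end{lemma}
\begin{proof}
Shorten the interval so that $a=\max w-w\leq\rho_0$ on it. The parallel bodies $K+aB$ have curvatures $\kappa_i\leq1/\rho_0$ with $a\kappa_i\leq\frac12$, and they move inwards with speed $\sum_i\kappa_i/(1-a\kappa_i)$. Locally they are graphs of functions $u$ with bounded $u_t$ and $D^2u$, so $Du$ is H\"older continuous. Hence $u_t=F(D^2u,x,t)$ with $F$ uniformly elliptic, convex in $D^2u$ and H\"older in $(x,t)$. Such equations have interior $C^{2,\alpha}$ estimates \cite{Wa}, and Schauder theory gives the higher ones. The last claim follows from these estimates, the bound on $\bar\rho$ and Lemma \ref{exist}.
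\end{proof}

By (\ref{supp}), $h-w$ is decreasing. Hence
\begin{equation}\label{mono}
r(K_t)\leq r(K_0)+w(t),\qquad x+\delta B\subset K_t,\ \ \delta\geq w(t)\ \Longrightarrow\ x+(\delta-w(t))B\subset K_0 .
\end{equation}
The next lemma places the flow between two deterministic ones.

\begin{lemma}\label{sand}
Let $-a\leq w\leq M$ on $[0,t]$, where $t<T$. Then $K_s+(M-w(s))B$ moves inwards at least as fast as its mean curvature. Let $F^\pm_s$ be deterministic mean curvature flows of smooth strictly convex bodies with $F_0^-+aB\subset K_0$ and $F^+_0=K_0+MB$. Then
\[
F^-_t+(a+w(t))B\subset K_t,\qquad K_t+(M-w(t))B\subset F^+_t .
\]
\end{lemma}
\begin{proof}
Adding a ball increases $\rr$ and decreases $\tr\rr^{-1}$. So the support function of $F^-+(a+w)B$ is a subsolution of (\ref{supp}), and $h+M-w$ is a subsolution of the deterministic equation.
\end{proof}

\section{Smoothness up to extinction}

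By (\ref{mono}), $T$ is almost surely finite. Since $h-w$ is monotone, $K_t$ converges to a compact convex set $K_T$. We first exclude corners.

\begin{lemma}\label{C1}
Almost surely, if $K_T$ has interior points, then each of its boundary points has a unique outer normal.
\end{lemma}
\begin{proof}
Suppose that the tangent cone $\mathcal C$ at $0\in\partial K_T$ is not a half-space. By Proposition \ref{scales} there are $M$ and $s_j\to0$ with $\osc_{[T-s_j,T]}w\leq M\sqrt{s_j}$. For $t\in[-1,0]$ put
\[
L^j_t=s_j^{-1/2}\Bigl(K_{T+s_jt}+\bigl(M\sqrt{s_j}+w(T)-w(T+s_jt)\bigr)B\Bigr).
\]
These sets decrease in $t$, and $L_0^j\to\mathcal C+MB$ locally. Along a subsequence $L^j_{-1}$ converges locally to a closed convex set $L\supset\mathcal C$. In particular $L+\mathcal C\subset L$.

Let $p$ be the normal at a point of differentiability of $\partial\mathcal C$. We claim that $L\subset\{x\cdot p\leq M\}$. Far along the ray through this point, $\mathcal C$ contains arbitrarily large balls arbitrarily close to $p^\perp$. If the claim fails, $L$ therefore contains balls of arbitrarily large radius $R$ which cross the plane $\{x\cdot p=M\}$ by a fixed amount. By Lemma \ref{sand}, a ball of radius $R\gg M$ in $L^j_{-1}$ leaves a concentric ball of radius $R-O(1/R)$ in $L_0^j$. This contradicts $L^j_0\subset\mathcal C+MB$.

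The cone $\mathcal C$ is the intersection of its supporting half-spaces at points of differentiability. So there are two different such normals $p,\tilde p$. Choose coordinates $(x',x_n)$ with $-e_n$ in the interior of $\mathcal C$. The planes $\{x\cdot p=M\}$ and $\{x\cdot\tilde p=M\}$ are graphs of affine functions $\ell,\tilde\ell$. Fix an open ball $D\subset\R^N$ containing $(Mp)'$ and a point where $\tilde\ell<\ell$.

For large $j$ the upper boundary of $L_t^j$ over $D$ is the graph of a concave function $u_j(t,\cdot)$. These functions are uniformly bounded on a larger ball, hence uniformly Lipschitz on $D$. By Lemma \ref{sand} and concavity, $\partial_tu_j\leq c\Delta u_j$ with $c>0$ independent of $j$. Thus $\ell-u_j$ is a supersolution of a heat equation on $[-1,0]\times D$, and $\ell-u_j\geq(\ell-\tilde\ell)_+-o(1)$. Comparison with the Dirichlet solution starting from $(\ell-\tilde\ell)_+$ gives $\liminf_j(\ell-u_j(0,\cdot))>0$ at every point of $D$. This is impossible, because $Mp\in L_0^j$ lies on the graph of $\ell$.
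\end{proof}

Fix $\delta\leq1/(8N)$ so small that $\PP[\sup_{[0,\delta]}|w|<\frac18]\geq\frac34$. Given $\eta>0$, call the flow {\em $\ell$-regular} on a time interval if $|\nu(s,x)-\nu(s',x')|\leq\eta$ for all boundary points with $|x-x'|\leq\ell$ and $|s-s'|\leq\ell^2$.

\begin{lemma}\label{double}
There is $\eta>0$ with the following property. Let $\rho(0)\geq1$ and $|w|\leq\frac18$ on $[0,t]$, where $t\leq\delta$ and $t<T$. Then $\rho\geq\frac12$ on $[0,t]$. If $t=\delta$ and the flow is $2$-regular on $[0,\delta]$, then $\rho(\delta)\geq2$.
\end{lemma}
\begin{proof}
The first claim follows from (\ref{radii}), and it gives $|A|^2\leq4N$. Let $\varrho$ be the smallest radius of curvature at a given point. By (\ref{evol}), in the barrier sense,
\[
(\partial_t-\Delta)(\varrho-w)\geq-2|\nabla\varrho|^2/\varrho-|A|^2\varrho .
\]
Fix $x_0\in\Sigma_\delta$ with normal $e$. Put $\chi=|X-w\nu-x_0|^2$ and $\psi=|\nu-e|^2/\eta^2$, and work on $\{\chi\leq1\}$. Since $(\partial_t-\Delta)(X-w\nu)=-w|A|^2\nu$, both $\nabla\chi$ and $(\partial_t-\Delta)\chi$ are bounded by $C$. Moreover
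\[
0\leq\psi\leq1,\qquad|\nabla\psi|\leq2|A|/\eta,\qquad(\partial_t-\Delta)\psi=-2|A|^2\nu\cdot e/\eta^2\leq-|A|^2/\eta^2 .
\]
The function $P=\varrho-w-\psi/64+3\chi-2t/\delta$ exceeds $\frac78$ at $t=0$ and on $\{\chi=1\}$. At a first point where $P=\frac78$ we have $\varrho\leq4$, hence $|A|^2\geq\frac1{16}$. There also $\nabla\varrho=\nabla\psi/64-3\nabla\chi$, so $2|\nabla\varrho|^2/\varrho\leq|A|^2/(128\eta^2)+C$. Therefore
\[
0\geq(\partial_t-\Delta)P\geq\frac{|A|^2}{128\eta^2}-C-\frac2\delta ,
\]
which is false for small $\eta$. So $P>\frac78$ at $(\delta,x_0)$, where $\psi=0$ and $\chi\leq\frac1{64}$. This gives $\varrho>2$.
\end{proof}

We iterate this lemma. Given $\ell$, let $t_0=0$ and $\rho_0=2^{-j}\ell\leq\rho(0)$ with $j\geq1$. Let $t_{k+1}$ be the minimum of $t_k+\delta\rho_k^2$ and the first time after $t_k$ at which $|w-w(t_k)|=\rho_k/8$. If the former comes first, call the step {\em quiet} and put $\rho_{k+1}=\min(2\rho_k,\ell/2)$. Otherwise put $\rho_{k+1}=\rho_k/2$. By scaling and induction, as long as the flow exists and is $\ell$-regular,
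\begin{equation}\label{walk}
\rho(t_k)\geq\rho_k,\qquad\rho\geq\rho_k/2\quad\text{on }[t_k,t_{k+1}].
\end{equation}
The steps are quiet independently, with probability at least $\frac34$. So $\log_2\rho_k$ is a random walk with upward drift which visits its top level infinitely often, and $t_k\to\infty$. Let $k_*$ be its first visit to the top. The expected number of earlier visits to each level is bounded, whence
\begin{equation}\label{down}
\EE\,t_{k_*}\leq C\ell^2\quad\text{uniformly in }\rho(0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{MR} (i)]
Suppose that $K_T$ has interior points. Limits of normals of convex bodies are normals of the limit. By Lemma \ref{C1}, $\nu$ is therefore continuous on the compact set $\{(t,x):t\leq T,\ x\in\partial K_t\}$. So the flow is $\ell$-regular on $[0,T)$ for some rational $\ell$. Now (\ref{walk}) gives $\inf_{[0,T)}\rho>0$, contrary to Lemma \ref{reg}.

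Hence $K_T$ has no interior. The bound on $\bar\rho$ shows that its support function is $C^{1,1}$, so $\partial K_T$ contains no segment. Thus $K_T$ is a point.
\end{proof}

From now on we use freely that the flow exists as long as it contains a nondegenerate barrier.

\section{Flat droplets}

Call $K$ a {\em $\Lambda$-lens} if every center of a ball of radius $r(K)/2$ in $K$ is also the center of a disc of radius $\Lambda r(K)$ in $K$.

\begin{prop}\label{flat}
There is $\Lambda_0$ such that the flow of any smooth strictly convex $\Lambda_0$-lens has flat extinction with probability at least $\frac12$.
\end{prop}

The idea is that diffusion smoothens the two faces of a lens, and that the noise then brings them together before the rim can retreat. The rim is controlled by a deterministic barrier. Write $Z(L,d)=\{|x'|\leq L,\ |x_n|\leq d\}$.

\begin{lemma}\label{cyl}
Let $F_t$ be a deterministic mean curvature flow with $F_0\supset Z(L,d)$. If $\lambda\geq1$, $t\leq\lambda d^2$ and $L>C\lambda d$, then $F_t\supset Z\bigl(L-C\lambda d,\,(1-e^{-\lambda})d\bigr)$.
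\end{lemma}
\begin{proof}
Let $l=2d/\pi$ and $\Phi=\sqrt{l^2+|x'|^2}-l\log\cos(x_n/l)$ on $\{|x_n|<d\}$. Consider the trace of $D^2\Phi$ over the tangent space of a level set. The first summand contributes at most $N/l$, and its gradient has length at most $1$. So the second summand $f(x_n)$ contributes at most $f''/(1+f'^2)=1/l$. Hence the sets $\{\Phi\leq L-nt/l\}$ shrink at least as fast as their mean curvature. They start inside $Z(L,d)$ and contain the stated cylinder.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Put $\alpha=\frac1{100}$. Let $K_0$ be a $\kappa^{-1}$-lens with $\kappa$ small. We claim that with probability at least $1-\kappa^{\alpha/3}$ the flow reaches, at a stopping time, a $\kappa^{-6/5}$-lens of at most half the inradius, and that until then $K_t$ contains a disc of radius $\kappa^{-\alpha}r(K_t)$. Iterating this claim proves the proposition, since the failure probabilities have a small sum and the stopping times increase to $T$.

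Scale so that $r(K_0)=1$, and put
\[
d=\kappa^{1/3},\qquad e=\kappa^{3/2},\qquad L=\kappa^{1/4+\alpha}.
\]

{\em Step 1: The faces follow the heat equation.} Let $t_1$ be the first time at which $w=-1+d$. Outside an event of probability $C\kappa^{\alpha/2}$ we have $\kappa^\alpha\leq t_1\leq\kappa^{-\alpha}$, and $w\leq\kappa^{-\alpha}$ on $[0,t_1]$.

Call $x$ {\em deep} if $x+(1-d/4)B\subset K_0$. Take a deep point as the origin and its disc as horizontal. Over this disc, $K_0=\{-u_-\leq x_n\leq u_+\}$ with concave functions $u_\pm\geq0$. They are bounded by $C$, because $r(K_0)=1$. Hence their slopes are at most $C\kappa$ on the disc of half the radius. Using $r(K_0)=1$ again gives $u_+(0)+u_-(0)\leq2+C\kappa^2$. So $|u_\pm-1|\leq d/2$ for $|x'|\leq L_1=c\kappa^{-2/3}$.

Apply Lemma \ref{sand} with $a=1-d$ and $M=\kappa^{-\alpha}$, taking for $F_0^-$ a close inner approximation of $\{x:x+aB\subset K_0\}$. Over $|x'|\leq L_1/2$ the faces of $F_0^-$ and $F_0^+$ have heights $u_\pm-a$ and $u_\pm+M$, up to $O(\kappa^{2-\alpha})$. Since $\kappa^{-\alpha}/d\ll L_1$, Lemma \ref{cyl} shows that $F^-_t\supset Z(L_1/2,d/4)$ for $t\leq t_1$. Also $F_t^+\supset F^-_t+(a+M)B$, and both flows decrease. Thus each face $v$ of $F_t^\pm$ oscillates by at most $Cd$ over $|x'|\leq L_1/2$. By concavity $|\nabla v|\leq C\kappa$ for $|x'|\leq L_1/4$. There the graphical mean curvature equation and concavity give
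\[
\Delta v\leq\partial_tv\leq(1-C\kappa^2)\Delta v .
\]
Extend $u_\pm$ from $|x'|\leq L_1$ to $C\kappa$-Lipschitz functions on $\R^N$, and compare $v$ with the two heat flows. These differ by $O(\kappa^2)$, and on $|x'|\leq3$ the lateral boundary contributes at most $C\exp(-cL_1^2\kappa^\alpha)$. By Lemma \ref{sand}, the faces of $K_{t_1}$ over $|x'|\leq3$ therefore have heights
\begin{equation}\label{faces}
U_\pm+O(\kappa^{2-\alpha}),\qquad U_\pm=e^{t_1\Delta}u_\pm-1+d,\qquad|\nabla U_\pm|\leq C\kappa,\quad|D^2U_\pm|\leq C\kappa^{1-\alpha/2}.
\end{equation}
Applied to an incenter of $K_0$, this and (\ref{mono}) show that $r_1=r(K_{t_1})$ lies in $[d-C\kappa^{1-\alpha/2},d]$.

{\em Step 2: Inscribed cylinders.} Let $x\in K_{t_1}$ have distance $\delta(x)\geq r_1-e$ from the boundary. It is deep by (\ref{mono}), so we may use (\ref{faces}) with $x$ as the origin. Then $U_\pm(0)\geq\delta(x)-o(e)$, and $U_++U_-\leq2r_1+o(e)$ on $|x'|\leq1$ by the definition of $r_1$. Taylor's formula at distance $\kappa^{1/4}$ yields $|\nabla(U_++U_-)(0)|\leq C\kappa^{5/4-\alpha/2}$. Over $|x'|\leq2L$ the faces thus agree with two parallel planes up to $o(e)$. So $K_{t_1}$ contains a rotated copy of $Z(L,\delta(x)-o(e))$ centered at $x$.

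{\em Step 3: The cylinders survive.} Choose $I$ with $r'=2^{-I}r_1\in(e/2,e]$. For $0\leq i\leq I$ let $s_i$ be the first time after $t_1$ at which $w-w(t_1)=-(1-2^{-i})r_1$, and put $a_i=2^{-i-1}r_1$. Outside an event of probability $CI\kappa^{\alpha/2}$ we have $s_{i+1}-s_i\leq\kappa^{-\alpha}a_i^2$ for all $i<I$, and $w-w(t_1)\leq\kappa^{-\alpha}d$ on $[t_1,s_I]$.

Let $\delta(x)\geq r_1-\frac23r'$. We show inductively that $K_{s_i}$ contains a cylinder centered at $x$ of half-height $\delta(x)-(1-2^{-i})r_1-o(e)$. Removing a layer of thickness $a_i$ from this cylinder leaves a half-height between $a_i/4$ and $a_i$. Apply Lemma \ref{sand} on $[s_i,s_{i+1}]$ with $a=a_i$, and Lemma \ref{cyl} with $\lambda=C\kappa^{-\alpha}$. The radius decreases by at most $C\kappa^{-\alpha}a_i$, and the additional loss of height is exponentially small in $\kappa^{-\alpha}$. This completes the induction. The total loss of radius is at most $C\kappa^{-\alpha}d\leq L/2$.

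Taking for $x$ an incenter of $K_{t_1}$ and using (\ref{mono}), we get $0.9r'\leq r(K_{s_I})\leq r'$. By (\ref{mono}) again, every center of a ball of radius $r(K_{s_I})/2$ in $K_{s_I}$ satisfies $\delta(x)\geq r_1-\frac23r'$. So $K_{s_I}$ is a $\Lambda$-lens with $\Lambda=L/(2e)\geq\kappa^{-6/5}$.

Finally, on $[0,t_1]$ the body contains a disc of radius $L_1/2$ and has inradius at most $2\kappa^{-\alpha}$. On $[t_1,s_I]$ it contains a disc of radius $L/2$ and has inradius at most $2\kappa^{-\alpha}d$. Both ratios exceed $\kappa^{-\alpha}$, which proves the claim.
\end{proof}

Lenses are produced from slightly ellipsoidal bodies by a fast descent of the noise.

\begin{lemma}\label{erode}
Let $q$ be a traceless quadratic form with $\max_{S^N}|q|=1$. For each $\Lambda$ there is $\vartheta>0$, independent of $q$, with the following property. Suppose that after a translation $|h_0-R-sq|\leq\vartheta s$, where $R\geq2s>0$. Then the flow reaches eccentricity at least $\Lambda$, with a probability bounded below in terms of $\Lambda$ and an upper bound for $R/s$.

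If the smallest eigenvalue of $q$ is simple, the flow reaches a $\Lambda$-lens in the same sense, with constants depending also on the gap to the next eigenvalue.
\end{lemma}
\begin{proof}
Scale so that $s=1$. Put $\tilde q=q-\min q$ and $P_\theta=\{x:x\cdot p\leq\theta+\tilde q(p)\text{ for all }p\in S^N\}$. This set has inradius $\theta$. For small $\theta$ let $\vartheta=\theta/20$ and $a=R+\min q-\theta$. With positive probability $w$ first hits $-a$ at a time $t<\vartheta^2/(2N)$. The monotonicity of $h-w$, and Lemma \ref{sand} with balls of radius $\vartheta$, then give
\[
P_{0.9\theta}\subset K_t\subset P_{1.05\theta}.
\]
If $e_1$ belongs to the largest eigenvalue, then $\tilde q\geq p_1^2$ and $\pm\sqrt\theta e_1\in K_t$. This proves the first claim.

In the second case $c|p'|^2\leq\tilde q\leq2|p'|^2$ in suitable coordinates, so $K_t\subset C\sqrt\theta B$. A center $x$ of a ball of radius $r(K_t)/2$ in $K_t$ lies in $P_{0.6\theta}$. We need $x\cdot p+1.05\Lambda\theta|p'|\leq0.9\theta+\tilde q(p)$ for all $p$. For $|p'|\leq1/(4\Lambda)$ this follows from $x\in P_{0.6\theta}$. For the other $p$ it holds if $\theta$ is small, because $\tilde q(p)\geq c/(4\Lambda)^2$.
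\end{proof}

\section{Nearly round droplets}

Write $h=R+\text{(linear function)}+\varphi$, where $R$ is the mean of $h$ and $\varphi=\Pi h$ is the projection onto spherical harmonics of degree at least $2$. The operator $\mathcal L=-\Delta-N$ has the eigenvalue $\lambda_l=(l-1)(l+N)$ in degree $l$. Fix $k=n+5$, and let $\|\cdot\|_-,\|\cdot\|,\|\cdot\|_+$ be the norms of $H^{k-1},H^k,H^{k+1}$ defined by powers of $\mathcal L$. Put
\[
y=\|\varphi\|/R,\qquad z=1/R,\qquad\mu=N+\sigma^2/2,\qquad\mathrm d\tau=\mathrm dt/R^2 .
\]
Comparing $h$ with the inscribed and circumscribed balls gives, for small $y$,
\begin{equation}\label{ecc}
c\|\varphi\|_{L^2}/R\leq E-1\leq Cy .
\end{equation}
While $y$ is below a small constant $y_0$, we can expand (\ref{supp}) and use It\^o's formula. This gives, with a Brownian motion $\beta$,
\begin{align}
\partial_\tau\varphi&=-\mathcal L\varphi+G,\qquad G=G(z,\varphi)=-\sum_{j\geq2}z^{j-1}\Pi\tr(-\rr[\varphi])^j,\label{phi}\\
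\mathrm d\log R&=-(\mu+O(y^2))\,\mathrm d\tau+\sigma\,\mathrm d\beta .\label{logR}
\end{align}
By the product estimates in Sobolev spaces, the $j$-th term of $G$ has $\|\cdot\|_-$-norm at most $C^jy^{j-1}\|\varphi\|_+$. Hence
\begin{equation}\label{tame}
\|G\|_-\leq Cy\|\varphi\|_+,\qquad\|G\|_{L^2}\leq Cy\|\varphi\| .
\end{equation}
If $y<y_0$ on some interval $[t,T)$, then $\tau\to\infty$, by (\ref{logR}) and because $R\to0$.

\begin{lemma}\label{stable}
Let $\sigma<2$. If $y(0)<y_0$, the extinction is round with probability at least $1-(y(0)/y_0)^{c/\sigma^2}$. The constants $c,y_0>0$ are uniform for $\sigma\leq1$.
\end{lemma}
\begin{proof}
By (\ref{tame}), $\|\varphi\|$ decays at least at the rate $\lambda_2-Cy_0$. Since $\lambda_2-\mu=2-\sigma^2/2>0$, we get $y(\tau)\leq y(0)\exp(-c\tau/2-\sigma\beta(\tau))$ until $y$ reaches $y_0$. The right hand side tends to zero, and it reaches $y_0$ with probability $(y(0)/y_0)^{c/\sigma^2}$.
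\end{proof}

In the next two lemmas $\sigma\geq2$. Define $m\geq2$ by $\lambda_m\leq\mu<\lambda_{m+1}$. Then $m=2$ exactly if $\sigma^2<2n+10$. Split $\varphi=\varphi_\lo+\varphi_\hi$ into degrees $\leq m$ and $>m$. Fix $b\in(\mu,\lambda_{m+1})$ and $\vartheta\in(0,1]$, and put
\[
D=\vartheta^2\|\varphi_\lo\|^2-\|\varphi_\hi\|^2 .
\]
Constants, including $y_0$, may now depend on $\vartheta$. We take $y_0$ so small that the rate $\mu+O(y^2)$ in (\ref{logR}) is at most $(\mu+b)/2$, and that for $y\leq y_0$
\begin{equation}\label{cone}
\tfrac12\partial_\tau D+bD\geq\vartheta^2\bigl(b\|\varphi_\lo\|^2-\|\varphi_\lo\|_+^2\bigr)+\bigl(\|\varphi_\hi\|_+^2-b\|\varphi_\hi\|^2\bigr)-Cy\|\varphi\|_+^2\geq c\|\varphi\|_+^2 .
\end{equation}
So the condition $D>0$ is preserved. If instead $D\leq0$ and $y\leq y_0$ on $[0,\tau_1]$, then integration of (\ref{cone}), together with $\partial_\tau\|\varphi\|^2\leq0$, gives
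\begin{equation}\label{fast}
\sup_{\tau\leq\tau_1}e^{2b\tau}\|\varphi\|^2+\int_0^{\tau_1}e^{2b\tau}\|\varphi\|_+^2\,\mathrm d\tau\leq C_0^2\|\varphi(0)\|^2 .
\end{equation}
Linear instability alone does not exclude round extinction, since the flow might lie on the stable manifold of the shrinking sphere. The next lemma rules this out.

\begin{lemma}\label{null}
Let $\sigma\geq2$ and $Q\neq0$. The event $\mathcal S$ that $y<y_0$ and $D\leq0$ on some interval $[t,T)$ has probability zero.
\end{lemma}
\begin{proof}
{\em Step 1: For fixed $t$, almost surely $\varphi_\lo(t)\neq0$ on $\{T>t\}$.} By Lemma \ref{exist} and Proposition \ref{zeros} it suffices to connect any $w\in\mathcal W$ with $T>t$, through such paths, to one with $\varphi_\lo(t)\neq0$. Let $2\rho_0=\min_{[0,t]}\rho$, and consider
\[
w_{s,\Lambda}(t')=w(t')+\Lambda(t'-s)_+,\qquad0\leq s\leq t .
\]
By (\ref{radii}) and the uniform continuity of $w$, for all large $\Lambda$ and all $s$ the corresponding flow has $\rho(t')\geq\rho_0+\Lambda(t'-s)_+/2$. By Lemma \ref{reg} it exists beyond $t$. Decrease $s$ from $t$ to $0$, and then let $\Lambda\to\infty$. Then $\int_0^tH\leq\int_0^tN/\rho\to0$, so $\varphi_\lo(t)$ tends to $\varphi_\lo(0)$. This is not zero, because $Q\neq0$.

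{\em Step 2: The stable manifold.} Fix a rational $t$, condition on the past on $\{T>t\}$, and restart $\tau$ from zero at $t$. Let $\varphi^0$ and $R^0$ be the new initial values, so that $\varphi^0_\lo\neq0$. Let $\mathcal X$ be the space of continuous paths with $X(0)=0$ and $X(\tau)=o(\tau)$ at infinity, normed by $\sup|X(\tau)|/(1+\tau)$. Put
\[
z_X(\tau)=e^{\mu\tau-X(\tau)}/R^0,\qquad\mathcal O=\Bigl\{X\in\mathcal X:\ \|\varphi^0\|\sup_\tau e^{-b\tau}z_X(\tau)<c_1\Bigr\}.
\]
The set $\mathcal O$ is open and convex. Since $b>\mu$, the map $X\mapsto e^{-b\tau}z_X\in L^\infty$ is analytic. For $X\in\mathcal O$ consider the system
\begin{align*}
\psi_\hi(\tau)&=e^{-\tau\mathcal L}\varphi^0_\hi+\int_0^\tau e^{-(\tau-\tau')\mathcal L}G(z_X,\psi)_\hi\,\mathrm d\tau',\\
\psi_\lo(\tau)&=-\int_\tau^\infty e^{(\tau'-\tau)\mathcal L}G(z_X,\psi)_\lo\,\mathrm d\tau' .
\end{align*}
We use the norm whose square is the left hand side of (\ref{fast}) with $\tau_1=\infty$. As $\lambda_m<b<\lambda_{m+1}$, expansion in eigenfunctions bounds this norm of the two integrals by $C(\int e^{2b\tau}\|G\|_-^2)^{1/2}$. Enlarge $C_0$ if necessary and take $c_1$ small. By the product estimates the system is then a contraction on the ball of radius $C_0\|\varphi^0\|$. Its fixed point depends analytically on $X$. Put $\Gamma(X)=\psi_\lo(0)$. By (\ref{tame}),
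\[
\|\Gamma(X)\|\leq C\|\varphi^0\|^2\int_0^\infty e^{(\lambda_m-2b)\tau}z_X(\tau)\,\mathrm d\tau .
\]
If $X\in\mathcal O$, then $X_j=X+j\min(\tau,1)\in\mathcal O$, and $\Gamma(X_j)\to0$ by dominated convergence. So $\Gamma$ is not identically equal to $\varphi^0_\lo$. By Proposition \ref{zeros} the set $\mathcal Z=\{X\in\mathcal O:\Gamma(X)=\varphi^0_\lo\}$ is null for the law of $\sigma\beta$.

{\em Step 3: Conclusion.} For the actual flow let $X=\log(R/R^0)+\mu\tau$, so that $z_X=1/R$. By (\ref{logR}), $X$ is $\sigma\beta$ plus an adapted drift of size $O(y^2)$. Switch this drift off when $y$ reaches $y_0$ or $\int y^4\mathrm d\tau$ reaches $1$. By Girsanov's theorem the resulting process almost surely does not belong to $\mathcal Z$.

On $\mathcal S$, (\ref{fast}) and (\ref{logR}) give $\|\varphi\|=O(e^{-b\tau})$ and $z=O(e^{b'\tau})$ for some $b'<b$. Hence, for rational $t$ close enough to $T$, the drift is never switched off and $X\in\mathcal O$. By (\ref{phi}) and (\ref{fast}), $\varphi$ is then the fixed point of Step 2, so $X\in\mathcal Z$. Thus $\mathcal S$ is covered by countably many null sets.
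\end{proof}

\begin{lemma}\label{exit}
Let $\sigma\geq2$. There is $y_1>0$ such that for $y(0)\leq y_1$, with probability at least $\frac12$, either $\mathcal S$ occurs or the flow reaches a body with $y=y_0$ and $D>0$.
\end{lemma}
\begin{proof}
While $D\leq0$ and $y\leq y_0$, we have $y\leq C_0y_1\exp(-c\tau-\sigma\beta)$ by (\ref{fast}) and (\ref{logR}). For small $y_1$ this bound stays below $y_0$ with probability at least $\frac12$. It remains to show that once $D>0$, the level $y_0$ is reached almost surely.

For $D>0$ put $Y=\log(\|\varphi_\lo\|/R)$, so that $e^Y\leq y\leq2e^Y$. By (\ref{tame}) and $\lambda_m\leq\mu$, the process $Y$ has martingale part $-\sigma\beta$ and drift at least $-C_1e^Y$. We may assume $C_1y_0\leq1$. Since $\sigma^2\geq4$, It\^o's formula shows that $Y+C_1e^Y$, stopped at $y=y_0$, is a local submartingale. It is bounded above, so its total quadratic variation is finite. As this variation grows at least like $\sigma^2\tau$, the stopping must occur.
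\end{proof}

The last lemma, valid for every $\sigma>0$, connects arbitrary bodies with this local analysis.

\begin{lemma}\label{entry}
For all $\Lambda$ and $y_1>0$ there is $c>0$ such that from any smooth strictly convex body with $E(0)\leq\Lambda$ the flow reaches $y\leq y_1$ with probability at least $c$.
\end{lemma}
\begin{proof}
Normalize so that $B\subset K_0\subset2\Lambda B$. For any $M$, with positive probability $w$ reaches $M$ before $-\frac12$ and before time $1/(8N)$. Then $MB\subset K_t\subset(M+2\Lambda)B$, by Lemma \ref{sand} and the monotonicity of $h-w$. After restarting and rescaling we may thus assume $B\subset K_0\subset(1+\zeta)B$, with $\zeta$ as small as we like.

Compare with the flows of these two balls. There is $s>0$, independent of small $\zeta$, such that with probability at least $0.9$ the following holds on $[0,s]$. The surface lies between concentric spheres with radii close to $1$ and differing by at most $2\zeta$, and by convexity $|\nu(t,x)-x|\leq\eta/4$. The flow is then $\ell$-regular for $\ell\leq\eta/2$.

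By (\ref{down}) we can fix such an $\ell$ with $\PP[t_{k_*+1}\leq s]\geq0.9$. With probability at least $\frac12$ both events occur, step $k_*$ is quiet, and the H\"older norm of $w$ on $[0,s]$ is bounded by a constant. By (\ref{walk}) and Lemma \ref{reg}, all derivatives of $A$ at time $t_{k_*+1}$ are then bounded independently of $K_0$ and $\zeta$. By interpolation the surface is smoothly close to a sphere if $\zeta$ is small, and so $y\leq y_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MR} (ii)--(iv)]
We use the following zero-one principle in the Brownian filtration $(\mathcal F_t)$. Let $\mathcal A\in\mathcal F_T$ and $t_0\geq0$. Suppose that for each $\Lambda$ there is $c>0$ with $\PP[\mathcal A|\mathcal F_t]\geq c$ on $\{t<T,\ E(t)<\Lambda\}$ for all rational $t\geq t_0$. Then $\mathcal A$ holds almost surely on $\{t_0<T,\ \liminf_{t\uparrow T}E(t)<\infty\}$. Indeed, the martingale $\PP[\mathcal A|\mathcal F_t]$ is continuous and equals $1_{\mathcal A}$ at time $T$.

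(ii) By Lemmas \ref{entry} and \ref{stable}, round extinction has positive probability and the principle applies to it. This gives the dichotomy. For $\sigma=0$ the rescaled surfaces converge smoothly to a sphere \cite{GH,Hu}, so $y<y_0/2$ at some fixed time. By Lemma \ref{exist} this remains true with probability tending to one as $\sigma\to0$, and Lemma \ref{stable} gives the last claim.

(iii) Combine Lemmas \ref{entry}, \ref{exit} and \ref{null}. On $\{t<T,\ E(t)<\Lambda\}$ the flow later reaches a body with $y=y_0$ and $D>0$, with conditional probability at least $c(\Lambda,\vartheta)$.

Take first $\vartheta=1$. By (\ref{ecc}) such a body has $E\geq1+c_2$, with $c_2>0$ independent of $\Lambda$. Apply the principle, for each rational $t_0$, to the event that $E\geq1+c_2$ at some time in $[t_0,T)$. This excludes round extinction.

Now let $\sigma^2<2n+10$, so that $\varphi_\lo$ is a traceless quadratic form. Given $\Lambda'$, take $\vartheta$ so small that Lemma \ref{erode}, with $\Lambda'$ in place of $\Lambda$, applies to every body with $y=y_0$ and $D>0$. For these bodies $R/s\leq C/y_0$. The principle gives $\limsup E\geq\Lambda'$ almost surely, and $\Lambda'$ was arbitrary.

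For $n=2$ the eigenvalues of $q$ are $\pm1$. So Lemma \ref{erode} produces a $\Lambda_0$-lens, and by Proposition \ref{flat} the principle applies to flat extinction. Since flat extinction implies $E\to\infty$, the event $\{\liminf E<\infty\}$ is null.

(iv) Consider the path $w(t)=M\min(t,1)$ with $M$ large. As in Step 1 of Lemma \ref{null}, $h(1)=h_0+M+o(1)$ uniformly as $M\to\infty$. For $t\geq1$ let $\bar R=(M^2-2N(t-1))^{1/2}$ and $\tau=\int_1^t\bar R^{-2}$. Fix $\tau_1,\zeta>0$. For smooth $\psi$ we have $\tr\rr[\bar R+\psi]^{-1}=N/\bar R+\mathcal L\psi/\bar R^2+O(\bar R^{-3})$. Hence for large $M$ the functions
\[
\bar R+e^{-\tau\mathcal L}h_0\pm\zeta e^{(N+1)\tau}
\]
are a supersolution and a subsolution of (\ref{supp}) for $\tau\leq\tau_1$, and they enclose $h$.

Up to constant and linear terms, $e^{\lambda_2\tau_1}e^{-\tau_1\mathcal L}h_0$ tends to a positive multiple of $p\cdot Qp$ as $\tau_1\to\infty$. Choose $\tau_1$ large, then $\zeta$ small, then $M$ large. The body at $\tau=\tau_1$ then satisfies, with strict inequalities, the hypotheses of the second part of Lemma \ref{erode} with $\Lambda=\Lambda_0$. By Lemma \ref{exist} the same holds for an open set of paths, which has positive Wiener measure. Lemma \ref{erode} and Proposition \ref{flat} finish the proof.
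\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{LS}, the level set equation of (\ref{SMCF}) started from a truncation of $d_0$ has a unique pathwise solution $U$. It depends continuously on the path in the uniform norm, and almost surely $u^\varepsilon\to\pm1$ locally uniformly in $\{\pm U>0\}$.

Fix $t<T$. For small $|\delta|$ and smooth paths close to $w$, the classical flows starting from $h_0+\delta$ exist on $[0,t]$ by Lemma \ref{exist}. They are the $\delta$-level sets of the corresponding level set solutions. Passing to the limit in the path and then letting $\delta\to0$ shows that $U<0$ inside and $U>0$ outside $\Sigma_t$. For $a_0=1$ we have $\sigma^2=\frac92\in[4,2n+10)$, so Theorem \ref{MR} (iii) applies.
\end{proof}

\end{document}
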